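\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[in]{fullpage}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{\sc Remark}

\DeclareMathOperator{\HC}{HyperCom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\eu}{eu}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\fT}{\mathfrak{T}}
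\newcommand{\fa}{\mathfrak{a}}
\newcommand{\un}{\underline{n}}

\begin{document}

\title{Quantum cohomology over the moduli spaces of points in $\CC^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct and solve a Gromov--Witten theory in which rational curves are replaced by trees of $d$-dimensional projective spaces. To every smooth projective variety acted on by the translations and homotheties of $\CC^d$ we attach proper moduli stacks of flow trees. Their virtual classes define an algebra over the homology of the Chen--Gibney--Krashen operad, which answers a question of Dotsenko, Hoefel, Shadrin and Solomadin. In particular, we obtain the quantum cohomology of a projective space in every dimension $d$; for $d=1$ it is the usual one. We prove a mirror theorem that computes all these invariants from an equivariant cohomology ring. We also prove a Givental--Teleman classification that holds for all $d$, and for smooth algebras as well as semisimple ones.
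\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

In the early 1990s, Kontsevich and Manin \cite{KM} recognized that the genus zero Gromov--Witten invariants of a projective variety amount to an action of the homology of the spaces $\overline{\mathcal M}_{0,n+1}$ on the cohomology of that variety. Algebras over this operad, which Getzler \cite{Ge} called hypercommutative, owe their prominence to three facts. Enumerative geometry produces them \cite{Be}, mirror theorems compute them \cite{Gi2}, and the semisimple ones can be classified \cite{Gi3,Te}.

\subsection*{An operad in search of algebras}
The space $\overline{\mathcal M}_{0,n+1}$ is the case $d=1$ of the variety $T_{d,n}$ of Chen, Gibney and Krashen \cite{CGK}. That variety compactifies the configurations of $n$ points of $\CC^d$ modulo the group $G$ of translations and homotheties. Continuing work of Westerland \cite{We}, Dotsenko, Hoefel, Shadrin and Solomadin \cite{DHSS} showed that the operad
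\[
\HC_d=\{H_\bullet(T_{d,n})\}
\]
shares most formal features of the classical one. They single out as an important open question the search for its algebras: what, for $d>1$, plays the role of Gromov--Witten invariants? The same gap is visible from the enumerative side, where Chekeres, Kandel, Losev, Mnev, Wernli and Youmans \cite{CKL} count quasimaps between projective spaces and look for a higher quantum cohomology behind their numbers. The basic difficulty is that the deformation theory of a map from a $d$-fold occupies $d+1$ cohomological degrees, so the usual construction of a virtual class does not apply.

\subsection*{New results}
In this paper we prove analogues of all three facts for every $d$.

We begin with the construction. Let $X$ be a smooth projective variety with an action of $G$, and let $F$ be the fixed locus of the homotheties centred at the origin. Using the action, one can zoom in on $f\in X$ at any point of $\CC^d$, or zoom out to infinity; either way, one converges to a point of $F$. We compactify the space of pairs (configuration, $f$) modulo $G$ by a stack $\calF_n(X)$ of \emph{flow trees}, so that these limits become morphisms $\ev_1,\ldots,\ev_n,\ev_0$ to $F$. This stack is proper, Deligne--Mumford, and has a virtual class. The classes
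\[
\Omega_n(a_1,\ldots,a_n)=(\st\times\ev_0)_*\bigl(\ev_1^*a_1\cdots\ev_n^*a_n\cap[\calF_n(X)]^{\vir}\bigr)\in H^\bullet(T_{d,n})\otimes H^\bullet(F)
\]
make $H^\bullet(F)$ a $\HC_d$-algebra. The virtual class exists for all $d$ because the relevant deformation theory is that of a tree, and not that of a $d$-fold.

There are many such $X$. They include the spaces of quasimaps from $\PP^d$ to $\PP^r$, and the Hilbert schemes of points and fine moduli spaces of stable sheaves on $\PP^2$. For $d=3$ they include the Klein quadric, whose two fixed components are an $\alpha$-plane and a $\beta$-plane, as in the twistor picture sketched in \cite{DHSS}. The first family gives a \emph{quantum cohomology of $\PP^r$ in dimension $d$}. We prove that for $d=1$ it is the genus zero Gromov--Witten theory of $\PP^r$.

Next, we solve the theory. There is a canonical identification $H^\bullet(F)[z]\cong H^\bullet_{\Gm}(X)$. Our mirror theorem says that, under this identification, the series
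\[
J(t)=t+\sum_{n\ge2}\frac1{n!}\int_{T_{d,n}}\frac{\Omega_n(t,\ldots,t)}{z-\sigma}
\qquad\text{equals}\qquad
z^d\bigl(e^{\theta(t)/z^d}-1\bigr).
\]
Here $\sigma$ is the Kapranov class, the exponential is taken in $H^\bullet_{\Gm}(X)$, and $\theta$ is the unique series, regular in $z$, for which the right hand side is $t+O(z^{-1})$. The series $J$ determines all the classes $\Omega_n$. For $\PP^r$, the whole theory reduces to multiplying polynomials in a Newton interpolation basis.

Finally, we classify. Every $\HC_d$-algebra has an underlying commutative algebra $A$. We show that if $A$ is \emph{smooth}, then the given algebra is a Givental transform of $A$, and that the transform is unique if $A$ is semisimple. For $d=1$ and semisimple $A$, this is the genus zero Givental--Teleman theorem in the form of Arsie, Buryak, Lorenzoni and Rossi \cite{ABLR}. The smooth case is, as far as we know, new even for $d=1$. It follows that the genus zero part of any semisimple cohomological field theory extends uniquely from $\overline{\mathcal M}_{0,n+1}$ to $T_{d,n}$ for all $d$.

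Several ideas here have a history. Operations defined by gradient flow trees are familiar in real Morse theory, see \cite{CN}. Broken $\Gm$-orbits occur in Gromov--Witten theory \cite{MM}, and $T_{d,n}$ is related to a Chow quotient by $G$ in \cite{GG}. That quantum cohomology should be the equivariant Morse theory of a space of polynomial loops is Givental's proposal \cite{Gi1}, which Iritani \cite{Ir} made rigorous for toric quantum $D$-modules. We twice use Givental's argument \cite{Gi2} of comparing localization with polynomiality in $z$. The resulting characterization of a splitting of equivariant cohomology resembles that of stable envelopes \cite{MO}. The splitting axiom is proved by the method of Behrend \cite{Be}. The link between the Givental action and Koszul's braces comes from \cite{DSV,DHSS}.

\subsection*{Further questions}
Our construction needs $X$ to be smooth. It therefore does not give a $d$-dimensional theory for an arbitrary target variety, whose spaces of quasimaps are usually singular. We expect that the relative Donaldson--Thomas theory of the universal family over $T_{3,n}$ defines a $\HC_3$-algebra on the cohomology of the Hilbert schemes of $\PP^2$, but we do not prove this. It would also be interesting to classify the algebras for which $A$ is a singular complete intersection; Remark~\ref{rem:sharp} shows that the answer is different from the smooth case.

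\subsection*{Structure of the paper}
Section~\ref{sec:rec} contains recollections. In Section~\ref{sec:flow}, we construct the stack of flow trees, and prove its properness (Theorem~\ref{th:proper}) and the splitting axiom (Theorem~\ref{th:split}). In Section~\ref{sec:pencil}, we describe $\HC_d$-algebras by flat connections, and compute those that come from deformations of commutative algebras (Theorem~\ref{th:exp}). Section~\ref{sec:mirror} proves the mirror theorem (Theorem~\ref{th:mirror}), and Section~\ref{sec:proj} applies it to projective spaces (Theorem~\ref{th:proj}). The classification (Theorem~\ref{th:class}) is in Section~\ref{sec:class}.

\subsection*{Conventions}
Varieties are complex, and (co)homology has rational coefficients. We put $\un=\{1,\ldots,n\}$ and $I^c=\un\setminus I$. The Koszul sign rule is understood, and generating series are evaluated on even elements. A formal series on a vector space $V$ is a sequence of symmetric multilinear maps, so $V$ may be infinite-dimensional; $\partial_a$ is the derivative along $a\in V$. A series is \emph{regular} if it contains no negative powers of $z$.

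The group $G=G_d$ consists of the maps $g_{c,\rho}\colon\eta\mapsto c+\rho\eta$ of $\CC^d$, and $\Gm=\{g_{0,\rho}\}$. Groups act on the right, and we abbreviate $fg_{0,\rho}$ to $f\rho$. We compute $H^\bullet_{\Gm}(M)$ from the Borel models $(M\times(\CC^k\setminus0))/\Gm$, where $\lambda$ acts on $\CC^k$ by $\lambda^{-1}$, and $z$ is the hyperplane class. Thus a line of weight $j$ has Chern class $-jz$. Equivariant Euler classes are denoted by $\eu$.

\subsection*{Conflicts of notation}
In \cite{DHSS}, the space $T_{d,n}$ is denoted by $\overline{\mathcal{CGK}}_d(n)$. Our class $\sigma$ is nef, and our generators $\mu_n^{(p)}$ differ from those of \cite{DHSS} by $(-1)^p$. This accounts for the signs in \eqref{eq:rel}.

\section{Recollections}\label{sec:rec}

\subsection{The Chen--Gibney--Krashen operad}
For $n\ge2$, the variety $T_{d,n}$ is smooth and projective of dimension $d(n-1)-1$, and $T_{d,2}=\PP^{d-1}$. Its boundary is a normal crossing divisor with components
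\[
D_I\cong T_{d,I^c\sqcup\{\star\}}\times T_{d,I},\qquad I\subsetneq\un,\quad |I|\ge2,
\]
whose inclusions are the compositions of an operad. A $\HC_d$-algebra is thus a space $V$ with $S_n$-equivariant maps $\Omega_n\colon V^{\otimes n}\to H^\bullet(T_{d,n})\otimes V$ such that
\begin{equation}\label{eq:split}
\Omega_n|_{D_I}=\Omega_{I^c\sqcup\{\star\}}\circ_\star\Omega_I .
\end{equation}
The degree zero part of $\Omega_2$ is a commutative associative product, called the \emph{underlying product}.

Let $\sigma_I$ be the pullback of the hyperplane class along $T_{d,n}\to\PP((\CC^d)^I/\CC^d)$, and let $\sigma=\sigma_{\un}$. Then
\begin{equation}\label{eq:sigma}
\sigma_I=\sigma-\sum_{I\subseteq I'\subsetneq\un}D_{I'} .
\end{equation}
On $D_I$, the classes $\sigma$ and $\sigma_I$ restrict to the classes $\sigma$ of the first and of the second factor, respectively.

We shall use the standard charts \cite{FM,CGK}. Let $\tau$ be a rooted tree with leaves $\un$. Its \emph{legs} are the leaves and the root, and its \emph{edges} join two vertices. Every vertex has at least one input, and $\tau$ is \emph{stable} if every vertex has at least two. Take a coordinate $\epsilon_e\in\Aff^1$ for each edge, and $x_e\in\Aff^d$ for each edge or leaf. Each vertex $v$ carries a copy of $\Aff^d$ with coordinate $y_v$. A leaf $i$ at $v$ marks the point $y_v=x_i$, and an edge $e$ from $w$ to its parent $v$ imposes
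\[
y_v=x_e+\epsilon_ey_w .
\]
For $\epsilon_e\ne0$ this identifies the two affine spaces, and for $\epsilon_e=0$ it attaches the space of $w$ at the point $x_e$. Let $U_\tau$ be the open set where the marked and attaching points in each of the resulting affine spaces are distinct. For stable $\tau$ we obtain smooth morphisms $U_\tau\to T_{d,n}$. They cover $T_{d,n}$, and the $\epsilon_e$ are equations of the boundary components.

\begin{theorem}[{\cite[Th.~4.1 and 8.2]{DHSS}}]\label{th:DHSS}\leavevmode
\begin{enumerate}
\item The operad $\HC_d$ is generated by the symmetric operations $\mu_n^{(p)}=\sigma^p\cap[T_{d,n}]$, $n\ge2$, $p\ge0$. Its defining relations are, for $i\ne j\in\un$ and $m\ge d$,
\begin{equation}\label{eq:rel}
\sum_{q\ge1}(-1)^{q-1}\sum_{\substack{I_1\sqcup\cdots\sqcup I_q=\un,\ I_k\neq\varnothing,\ i,j\in I_1\\ p_1+\cdots+p_q+q-1=m}}
\mu^{(p_q)}_{I_q\sqcup\{\star\}}\circ_\star\cdots\circ_\star\mu^{(p_2)}_{I_2\sqcup\{\star\}}\circ_\star\mu^{(p_1)}_{I_1}=0 .
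\end{equation}
\item The colimit $\HC_\infty$ along the inclusions $T_{d,n}\subset T_{d+1,n}$ is generated by the commutative binary operations $\nu^{(p)}=[\PP^p]$, $p\ge0$. Its defining relations say that $\sum_p\nu^{(p)}z^p$ is associative.
\end{enumerate}
\end{theorem}

\subsection{Attractors and their interpolation}\label{sec:DG}
Let $\Gm$ act on a smooth projective variety $X$, with fixed locus $F$. The normal bundle of $F$ is $N^+\oplus N^-$, according to the sign of the weights. Let $\Gm$ act on the hyperbola $uu'=\epsilon$ by $(u,u')\lambda=(u\lambda,u'\lambda^{-1})$.

Equivariant maps to $X$ from the $u$-line and from the $u'$-line form the attractor $X^+$ and the repeller $X^-$. These are smooth over $F$, and the normal bundle of $F$ in $X^\pm$ is $N^\pm$ \cite{BB}. Equivariant maps from the hyperbolas form a scheme $\widetilde X$, smooth and of finite type over $\Aff^1$ \cite{Dr,DG}. We record a point of $\widetilde X$ by its values $(f,f')$ at $u=1$ and at $u'=1$. The fibre $\widetilde X_\epsilon$ is $\{f'=f\epsilon\}$ for $\epsilon\ne0$, and
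\begin{equation}\label{eq:fibre}
\widetilde X_0=X^+\times_FX^- .
\end{equation}

These three schemes also represent the derived spaces of equivariant maps. Indeed, the sources are flat and affine over the base and $\Gm$ is reductive. The tangent complex at a map $\phi$ is therefore the vector bundle of invariant sections of $\phi^*T_X$, placed in degree zero, and the representability criterion \cite[App.~C]{TV} applies.

\subsection{Expansions and virtual classes}
We use the expansions of Li \cite{Li} in the universal form of \cite[Sec.~2]{ACFW}. Let $\mathcal A=[\Aff^1/\Gm]$. There are smooth Artin stacks $\mathfrak E\to\mathcal A$ and $\mathfrak E_0$ which parametrize, respectively, the expansions of a family along a singular locus $uu'=\epsilon$ and along a smooth relative divisor. An expansion inserts a chain of $\PP^1$-bundles, which we call \emph{tubes}. With $k$ tubes, $\mathfrak E$ has a chart with coordinates $\epsilon_0,\ldots,\epsilon_k$, where $\epsilon=\epsilon_0\cdots\epsilon_k$, and $\mathfrak E_0$ has a chart with coordinates $\epsilon_1,\ldots,\epsilon_k$. In both cases $\Gm^k$ rescales the tubes.

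A representable quasi-smooth morphism $p$ of derived Artin stacks has a virtual pullback $p^!$. Virtual pullbacks are compatible with composition and base change, and commute with proper pushforwards \cite{Ma,Kh}. We also use the virtual localization formula for quasi-smooth Deligne--Mumford stacks \cite{GP,AKLPR}.

\section{Flow trees}\label{sec:flow}

\subsection{The family of frames}
A \emph{frame} on $\Aff^d$ is a parametrization $\eta\mapsto c+\rho\eta$. The group $G$ acts simply transitively on frames, by $(c,\rho)g_{b,\lambda}=(c+\rho b,\rho\lambda)$. A frame is also a point of $\Aff^{d+1}$ off the hyperplane $\rho=0$. This suggests how frames should degenerate. Let $\pi\colon T_{d+1,n+1}\to T_{d+1,n}$ forget the last point, and put
\[
P=\pi^{-1}(T_{d,n})\setminus T_{d,n+1}\longrightarrow T_{d,n}.
\]

\begin{lemma}\label{lem:frames}
Over $U_\tau$, the family $P$ is glued from the following open pieces.
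\begin{itemize}
\item Each vertex $v$ gives $P_v=U_\tau\times G$, with coordinates $(c_v,\rho_v)$.
\item Each edge $e$ from $w$ to its parent $v$ gives $P_e=\{(\xi,u,u')\in\Aff^d\times\Aff^2\colon uu'=\epsilon_e\}$. Its open subsets $u\ne0$ and $u'\ne0$ are identified with $P_v$ and $P_w$ by
\[
(c_v,\rho_v)=(x_e+u\xi,u),\qquad (c_w,\rho_w)=(\xi/u',1/u').
\]
\item Each leaf gives a piece with coordinates $(\xi,u)$, and the root gives a piece with coordinates $(\xi,u')$. These are glued by the same formulas.
\end{itemize}
The action of $G$ on frames extends to $P$, and the piece of each edge or leg is induced from the $\Gm$-curve $\xi=0$. Denote by $\Delta_i$ the divisor $u=0$ of the leaf $i$, and by $\Delta_0$ the divisor $u'=0$ of the root. Over $D_I$, the family $P$ is the union of the families of the two factors, glued along $\Delta_\star$ and $\Delta_0$.
\end{lemma}

\begin{proof}
We read this off the charts of $T_{d+1,n+1}$. If the last leaf sits at a vertex $v$ of $\tau$, its position is a point $(c_v,\rho_v)$ with $\rho_v\ne0$. Otherwise it sits at a new binary vertex inserted in an edge or a leg. Normalize the coordinate at that vertex so that the other input is at $0$ and the last leaf is at $(\xi,1)$. Let $u$ and $u'$ be the parameters of the edges above and below it. This gives the stated formulas.

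The element $g_{b,\lambda}$ acts by $(\xi,u,u')\mapsto((\xi+b)/\lambda,u\lambda,u'/\lambda)$. The actions defined in different charts agree on a dense open subset, hence everywhere. The remaining claims are visible in the formulas.
\end{proof}

Over $D_I$, the family $P$ has a singular locus of the form $uu'=\epsilon$. These loci and the divisors $\Delta_i$ are pairwise disjoint and $G$-invariant, so we may expand along all of them. The divisors $D_I$ define a smooth morphism $T_{d,n}\to\prod_I\mathcal A$. We put
\[
\fT_n=\Bigl(T_{d,n}\times_{\prod_I\mathcal A}\prod_I\mathfrak E\Bigr)\times\mathfrak E_0^{\,n+1}.
\]
This is a smooth Artin stack, flat over $T_{d,n}$ and of the same dimension. It carries the universal expansion $\widetilde P$, with an action of $G$.

Inserting tubes subdivides edges and legs by unary vertices. Hence $\fT_n$ has smooth charts $U_\tau$ indexed by \emph{all} rooted trees, where the input of each unary vertex is placed at $0$. Over these charts, $\widetilde P$ is still described by Lemma~\ref{lem:frames}.

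\subsection{The moduli stack}
Let $X$ be a smooth projective variety with an action of $G$, and let $F=X^{\Gm}$. Consider the derived stack over $\fT_n$ of $G$-equivariant maps $\phi\colon\widetilde P\to X$. Put $f_v=\phi(0,1)$, computed on $P_v$. At a point of $U_\tau$ where all $\epsilon_e$ vanish, $\phi$ is the same as a collection of points $f_v\in X$ such that
\[
\lim_{\rho\to0}f_vg_{x_e,\rho}=\lim_{\rho\to\infty}f_wg_{0,\rho}
\]
for every edge $e$ from $w$ to $v$.

\begin{definition}
The map $\phi$ is a \emph{flow tree} if $f_v\notin F$ for every unary vertex $v$. We denote the stack of flow trees by $\calF_n=\calF_n(X)$.
\end{definition}

Each fibre of $\Delta_i$ is a copy of $\Gm\backslash G$. Restricting $\phi$ to it therefore defines $\ev_i\colon\calF_n\to F$, for $0\le i\le n$. Let $\st\colon\calF_n\to T_{d,n}$ be the projection.

\begin{theorem}\label{th:proper}
The stack $\calF_n(X)$ is a proper Deligne--Mumford stack, and the morphism $p\colon\calF_n(X)\to\fT_n$ is representable and quasi-smooth.
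\end{theorem}

\begin{proof}
Over any chart $U_\tau$, the family $\widetilde P$ is built by successively gluing the pieces of edges and legs along the open subsets $P_v$. Derived mapping stacks turn such gluings into fibre products. By Section~\ref{sec:DG}, the stack of all $\phi$ restricts over $U_\tau$ to the derived scheme
\begin{equation}\label{eq:chart}
\bigl\{(f_v)\colon\ (f_vg_{x_e,1},f_w)\in\widetilde X_{\epsilon_e},\quad f_vg_{x_i,1}\in X^+,\quad f_{\mathrm{root}}\in X^-\bigr\},
\end{equation}
with one condition for each edge and each leg. This is a derived fibre product of smooth $U_\tau$-schemes, so it is quasi-smooth over $U_\tau$. The automorphism group of $\phi$ is the product of the stabilizers in $\Gm$ of the points $f_v$ at the unary vertices. Flow trees are thus exactly the points with finite automorphism group, and they form an open Deligne--Mumford substack.

Let $\widetilde\calB$, $\calB^+$, $\calB^-$ be the stacks of equivariant maps to $X$, nonconstant on every tube, from expansions of the hyperbolas, of the $u$-line, and of the $u'$-line. Evaluation at the unexpanded ends gives morphisms
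\[
\widetilde\calB\to\Aff^1\times X\times X,\qquad\calB^\pm\to X .
\]
Over the chart of $T_{d,n}$ given by a stable tree, $\calF_n$ is the fibre product \eqref{eq:chart} with these stacks in place of $\widetilde X$ and $X^\pm$. Since $X$ and $T_{d,n}$ are proper, it suffices to prove that these three morphisms are proper.

Embed $X$ equivariantly in the projectivization of a $\Gm$-module $W=\bigoplus W_k$. On a nonconstant orbit, the limit at $0$ has smaller weight $k$ than the limit at $\infty$. So the number of tubes is bounded, and the three stacks are of finite type.

We check the valuative criterion over a discrete valuation ring with fraction field $K$, allowing finite extensions. For $f=\sum f_k\in W\otimes K$ nonzero, put
\[
\varphi_f(s)=\min_k(\val f_k+ks).
\]
This function is concave and piecewise linear, with rational corners. If $\val\rho=s$, the reduction of $f\rho$ is the sum of the terms that attain the minimum. It is therefore non-fixed exactly when $s$ is a corner. Its limits at $0$ and at $\infty$ have as weights the right and the left slope at $s$.

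Let $\epsilon=\rho'/\rho$ have positive valuation. We claim that the $K$-point $(f\rho,f\rho')$ of $\widetilde X_\epsilon$ extends over the valuation ring if and only if $\varphi_f$ is linear on $[\val\rho,\val\rho']$. If it extends, the two limits at the node agree. So the slopes at the two ends agree, and concavity gives linearity. Conversely, let $j$ be the slope, and normalize so that $\rho=1$ and $\val f_j=0$. Then
\[
\sum_{k\ge j}f_ku^{k-j}+\sum_{k<j}f_k\epsilon^{k-j}(u')^{j-k}
\]
has integral coefficients, and its $W_j$-component vanishes nowhere. It defines the extension. In the same way, $f\rho$ extends as a point of $X^+$ (respectively, $X^-$) if and only if $\varphi_f$ is linear to the right (respectively, to the left) of $\val\rho$.

A $K$-point of one of our stacks is a chain of orbits $\rho\mapsto f\rho$. Each orbit has an interval of admissible values of $\val\rho$. This is $[0,\val\epsilon]$ for a hyperbola with $\epsilon\ne0$, a half-line for a component with one unexpanded end, and $\mathbb R$ for a tube. To extend the underlying expansion is to choose in each interval a finite nonempty set of rational numbers containing the endpoints. These numbers are the scales of the components of the special fibre.

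By the claim, the map extends if and only if the chosen sets contain all the corners in their intervals. At a node already present over $K$, the two limits agree over the valuation ring because they agree over $K$. The extension is nonconstant on all tubes if and only if the sets contain nothing but corners and endpoints. A non-fixed $f$ has a corner, so exactly one choice works. An isomorphism over $K$ between two such extensions matches the chosen sets. It is therefore given by units on the tubes, and so it extends.
\end{proof}

\subsection{The splitting axiom}
Put $[\calF_n]^{\vir}=p^![\fT_n]$ and $V=H^\bullet(F)$. Using Poincar\'e duality on $T_{d,n}\times F$, define
\[
\Omega_n(a_1,\ldots,a_n)=(\st\times\ev_0)_*\bigl(\ev_1^*a_1\cdots\ev_n^*a_n\cap[\calF_n]^{\vir}\bigr).
\]
By \eqref{eq:chart}, the virtual dimension of a fibre of $\st$ is $\dim X^-$ at $\ev_0$ minus the sum of the ranks of $N^-$ at $\ev_1,\ldots,\ev_n$. So $\Omega_n$ preserves degrees once the cohomology of each component of $F$ is shifted by twice the rank of $N^-$.

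\begin{theorem}\label{th:split}
The classes $\Omega_n$ make $H^\bullet(F)$ an algebra over $\HC_d$.
\end{theorem}

\begin{proof}
Symmetry is clear from the construction. Fix $I$, and mark the objects for $I^c\sqcup\{\star\}$ and for $I$ by one and two primes, respectively. Let $\iota\colon D_I\to T_{d,n}$ be the inclusion, and let $\mathfrak D\subset\fT_n$ be the preimage of $D_I$. In a chart, $\mathfrak D$ is the reduced divisor $\epsilon_0\cdots\epsilon_k=0$, where the product runs over the segments of the edge corresponding to $I$. The gluing morphism $\gamma\colon\fT'\times\fT''\to\mathfrak D$ is, in that chart, the morphism from the disjoint union of the branches $\epsilon_j=0$. It is finite and birational, so
\[
\iota^![\fT_n]=\gamma_*[\fT'\times\fT''].
\]

By Lemma~\ref{lem:frames}, the pullback of $\widetilde P$ along $\gamma$ is the union of $\widetilde P'$ and $\widetilde P''$. Restricting $\phi$ to the two parts gives a morphism of derived stacks
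\[
\calF_n\times_{\fT_n}(\fT'\times\fT'')\longrightarrow\calF'\times_F\calF''.
\]
In the charts \eqref{eq:chart}, it is induced by \eqref{eq:fibre}. That fibre product is transversal, since $X^\pm$ are smooth over $F$, and the conditions on unary vertices are the same on both sides. So the morphism is an equivalence. Applying $p^!$, we obtain
\[
\iota^![\calF_n]^{\vir}=\gamma_*\,\mathrm{diag}_F^!\bigl([\calF']^{\vir}\times[\calF'']^{\vir}\bigr).
\]
Capping with the classes $\ev_i^*a_i$ and pushing forward to $D_I\times F$ gives \eqref{eq:split}.
\end{proof}

\section{Flat connections and deformations of commutative algebras}\label{sec:pencil}

In this section, $V$ is a vector space over a field $\Bbbk$ of characteristic zero.

\subsection{Pencils of connections}
For a $\HC_d$-algebra $V$, we define formal series in $t\in V$ by
\[
J(t)=t+\sum_{n\ge2}\sum_{p\ge0}\frac{\mu_n^{(p)}(t,\ldots,t)}{n!\,z^{p+1}},\qquad Sa=\partial_aJ,\qquad C(a,b)=S^{-1}\partial_a\partial_bJ .
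\]
By Theorem~\ref{th:DHSS}(1), the series $J$ determines the algebra. The presentation of $\HC_d$ now takes the shape of a higher WDVV equation.

\begin{proposition}\label{prop:pencil}
The connection $\nabla_ab=\partial_ab+C(a,b)$ gives a bijection between $\HC_d$-algebra structures on $V$ and formal connections
\[
\nabla=\partial+z^{-1}C_1+\cdots+z^{-d}C_d
\]
on the tangent bundle of $V$ that are flat and torsion-free for all $z$.
\end{proposition}

\begin{proof}
By the formal Poincar\'e lemma, a flat torsion-free connection $\partial+O(z^{-1})$ has unique flat coordinates $J=t+O(t^2)$. So these connections correspond to arbitrary collections of symmetric operations $\mu_n^{(p)}$. Expand $S^{-1}=\sum_{q\ge1}(1-S)^{q-1}$. The coefficient of $z^{-m-1}$ in $C$ is then the generating series of the left hand sides of \eqref{eq:rel}.
\end{proof}

For $d=1$ this is the Dubrovin connection. Note that the substitution $z\mapsto z^d$ turns any $\HC_1$-algebra into an ungraded $\HC_d$-algebra.

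\subsection{The exponential formula}
Let $\ast=\sum_p\nu^{(p)}z^p$ be a commutative associative $\Bbbk[[z]]$-bilinear product on $V[[z]]$. By Theorem~\ref{th:DHSS}(2), it makes $V$ an algebra over $\HC_\infty$. We thus obtain compatible classes $\Omega_n$ on $T_{d,n}$ for all $d$, with $\Omega_2(a,b)=(a\ast b)|_{z=\sigma}$. We denote the resulting $\HC_d$-algebra by $V_\ast$.

\begin{theorem}\label{th:exp}
The series $J$ of the algebra $V_\ast$ is
\[
J(t)=z^d\bigl(\exp_\ast(\theta(t)/z^d)-1\bigr),
\]
where $\theta$ is the unique regular series with $\theta(0)=0$ for which the right hand side is $t+O(z^{-1})$.
\end{theorem}

\begin{proof}
The condition determines $\theta$ recursively in the degree in $t$. So it suffices to show that $\theta:=z^d\log_\ast E$ is regular, where $E=1+J/z^d$. Adjoining a unit if necessary, we assume that $1\in V$ is a unit for $\ast$.

We first show that $E=S1$. Let $\pi\colon T_{d,n+1}\to T_{d,n}$ forget the last point. Then
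\[
\Omega_{n+1}(a_1,\ldots,a_n,1)=\pi^*\Omega_n(a_1,\ldots,a_n).
\]
Indeed, this holds on the strata of binary trees, and their homology spans $\HC_\infty$. By \eqref{eq:sigma} we have $\sigma-\pi^*\sigma=D_{\un}$, where $D_{\un}=\PP^{d-1}\times T_{d,n}$. Hence
\[
\pi_*\frac1{z-\sigma}=\pi_*\frac{D_{\un}}{(z-\sigma)(z-\pi^*\sigma)}=\frac{z^{-d}}{z-\sigma}.
\]
Together with $\int_{\PP^{d-1}}(z-\sigma)^{-1}=z^{-d}$, this gives $\partial_1J=1+J/z^d$.

Next, let $m_\alpha$ be the operator $\alpha\ast{-}$, for $\alpha\in V$. We show that $S^{-1}m_\alpha S$ is regular. Let $\calC\subset P$ be the closure of the set of frames centred at the first marked point. Choose a chart with $x_e=0$ along the path from the first leaf to the root. There $\calC$ is glued from the curves $\xi=0$ of that path. So $\calC$ is smooth, and $\calC\to T_{d,n}$ is a family of chains of projective lines with a fibrewise $\Gm$-action. The fixed components and the Euler classes of their normal bundles are as follows.
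\begin{itemize}
\item The root section has Euler class $z-\sigma$, since $u'\cdot(x_i-x_j)_{i,j}$ identifies its normal bundle with the tautological line bundle.
\item The leaf section has Euler class $\lambda-z$, for a class $\lambda\in H^2(T_{d,n})$.
\item For each $I\ni1$, the nodes over $D_I$ form a copy of $D_I$. By Lemma~\ref{lem:frames}, the Euler class is $(\lambda'-z)(z-\sigma'')$. Here $\lambda'$ belongs to the leaf $\star$ of the first factor, and $\sigma''$ to the second factor.
\end{itemize}

For $\delta\in\CC^k\setminus0$, the linear map $(y,\rho)\mapsto(y,\rho\delta)$ sends $\calC\subset T_{d+1,n+1}$ into $T_{d+k,n+1}$. These maps descend to the Borel model of $\calC$. Pulling back $\Omega_{n+1}(a,t,\ldots,t,\alpha)$ for all $k$, we obtain an equivariant class on $\calC$, a formal sum over all degrees. Its integral is regular.

Each fixed component maps to a stratum on which the last leaf sits at an extra binary vertex. That vertex is inserted at the root, at the first leaf, or at the node, and its class $\sigma$ pulls back to $z$. By \eqref{eq:split}, it contributes the operator $m_\alpha$ in that position. Put
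\[
\overline Sa=a+\sum_{n\ge2}\frac1{(n-1)!}\int_{T_{d,n}}\frac{\Omega_n(a,t,\ldots,t)}{\lambda-z}.
\]
Summing the localization formulas over $n$, we find that
\[
m_\alpha(S-1)+(\overline S-1)m_\alpha+(\overline S-1)m_\alpha(S-1)=\overline Sm_\alpha S-m_\alpha
\]
is regular. For $\alpha=1$, the operator $\overline SS$ is both regular and $1+O(z^{-1})$, so $\overline S=S^{-1}$. This proves the claim.

Define a $\Bbbk[[z]]$-linear operator $U$ by $U\alpha=S^{-1}m_\alpha S1=S^{-1}(\alpha\ast E)$. It is regular and equals the identity at $t=0$, so $U^{-1}$ is regular too. Therefore
\[
\partial_a\theta=E^{-1}\ast Sa=U^{-1}a
\]
is regular. Since $\theta(0)=0$, so is $\theta$.
\end{proof}

\section{The mirror theorem}\label{sec:mirror}

We return to $X$ and $V=H^\bullet(F)$. The stacks $\calB^\pm$ from the proof of Theorem~\ref{th:proper} are proper, and quasi-smooth over $\mathfrak E_0$, so they have virtual classes. They carry morphisms $f$ to $X$ and $\ev$ to $F$, given by the values at the two ends. The group $\Gm$ acts on them so that $f$ is equivariant and $\ev$ is invariant. We define $\QQ[z]$-linear maps
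\begin{align*}
\Phi&\colon V[z]\to H^\bullet_{\Gm}(X),&\Phi(a)&=f_*\bigl(\ev^*a\cap[\calB^+]^{\vir}\bigr),\\
\Psi&\colon H^\bullet_{\Gm}(X)\to V[z],&\Psi(\alpha)&=\ev_*\bigl(f^*\alpha\cap[\calB^-]^{\vir}\bigr).
\end{align*}

\begin{lemma}\label{lem:Phi}
The maps $\Phi$ and $\Psi$ are mutually inverse. For $a\in V$, the class $\Phi(a)$ is the only equivariant class such that
\begin{equation}\label{eq:Phi}
\frac{\Phi(a)|_F}{\eu(N^-)}=a+O(z^{-1}).
\end{equation}
\end{lemma}

\begin{proof}
Consider a chart of $\calB^+$ with points $f_0=f,f_1,\ldots,f_k$ and parameters $\epsilon_1,\ldots,\epsilon_k$. The element $\lambda$ acts by $f_0\mapsto f_0\lambda$ and $\epsilon_1\mapsto\epsilon_1\lambda^{-1}$, and fixes the other coordinates. The fixed locus is $\{f\in F\}$.

Its part without tubes is $F$ itself, with normal bundle $N^+$. On the rest, the action involves only the first factor $\widetilde X$ of the chart, whose fixed locus is $X^-\subset\widetilde X_0$. So the virtual normal bundle there is an extension of $f^*N^+$ and the line of $\epsilon_1$. That line has nonzero weight, and its inverse Euler class is $O(z^{-1})$. Virtual localization gives
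\[
\Phi(a)|_F=\eu(N^-)\,\mathsf Sa\qquad\text{with}\qquad\mathsf S\in1+z^{-1}\End(V)[z^{-1}].
\]
The same computation for $\calB^-$ gives $\Psi(\alpha)=\mathsf S'\bigl(\alpha|_F/\eu(N^-)\bigr)$, with $\mathsf S'$ of the same form.

Thus $\Psi\Phi=\mathsf S'\mathsf S$ is both polynomial in $z$ and $1+O(z^{-1})$, so it is the identity. Restriction to $F$ is injective on $H^\bullet_{\Gm}(X)$, because $X$ is smooth and projective. So $\Psi$ is injective, and hence inverse to $\Phi$. Finally, if $\alpha|_F/\eu(N^-)=O(z^{-1})$, then $\Psi(\alpha)$ is polynomial and $O(z^{-1})$. Hence $\alpha=0$.
\end{proof}

\begin{theorem}\label{th:mirror}
Let $\ast$ be the cup product of $H^\bullet_{\Gm}(X)$, transported to $V[z]$ by $\Phi$. The $\HC_d$-algebra of flow trees in $X$ is $V_\ast$. In particular, its series $J$ is given by Theorem~\ref{th:exp}, its underlying commutative algebra is $H^\bullet(X)$, and it depends only on the action of $\Gm$.
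\end{theorem}

\begin{proof}
For $k\ge0$, let $G_{d+k}$ act on $X$ through the projection $G_{d+k}\to G_d$, so that the new translations act trivially. Theorem~\ref{th:split} gives classes $\Omega_n$ on $T_{d+k,n}$. The family of frames of $T_{d+k+1,n}$, restricted to $T_{d+k,n}$, is induced from that of $T_{d+k,n}$. So the derived stacks of flow trees are related by base change, and the classes $\Omega_n$ restrict to one another.

These classes therefore make $V$ an algebra over $\HC_\infty$. By Theorem~\ref{th:DHSS}(2), it remains to identify the binary operation.

Restrict $\Omega_2$ to the subspace $\PP^{k-1}\subset T_{d+k,2}$ on which $x_2-x_1$ lies in the new directions. Take a frame at the binary vertex centred at $x_1$. It turns $x_2-x_1$ into a vector $\delta\in\CC^k\setminus0$, and the flow tree into a point $f\in X$ with three chains attached. Rescaling the frame acts by $(f,\delta)\mapsto(f\lambda,\lambda^{-1}\delta)$. Since translation by $\delta$ acts trivially on $X$, the restriction of $\calF_2$ to $\PP^{k-1}$ is the Borel model of the derived fibre product
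\[
\calB^-\times_X\calB^+\times_X\calB^+,
\]
and $\sigma$ restricts to $z$. By base change and the projection formula,
\[
\Omega_2(a,b)|_{\PP^{k-1}}=\Psi\bigl(\Phi(a)\Phi(b)\bigr)\bmod z^k .
\]
As $k$ is arbitrary and $\Psi=\Phi^{-1}$, the binary operation is $\ast$.
\end{proof}

\section{Quantum cohomology of projective spaces in dimension $d$}\label{sec:proj}

Let $X_m$ be the projective space of $(r+1)$-tuples of polynomials of degree at most $m$ on $\CC^d$, with $G$ acting by substitution. Its points are quasimaps from $\PP^d$ to $\PP^r$. The fixed components are the spaces
\[
F_k=\PP^{\ell_k-1},\qquad\ell_k=(r+1)\binom{k+d-1}{d-1},\qquad0\le k\le m,
\]
of quasimaps of degree $k$ from $\PP^{d-1}$. Zooming in at a point extracts the lowest Taylor term there, and zooming out extracts the terms of top degree. A flow tree is thus a collection of quasimaps from the components of a tree of projective spaces that agree along the double divisors. For $d=1$, cancelling the common zeros at the special points turns it into a stable quasimap in the sense of \cite{CK,MOP}.

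Write $H^iq^k$ for the $i$-th power of the hyperplane class of $F_k$, where $0\le i<\ell_k$. We have
\[
H^\bullet_{\Gm}(X_m)=\QQ[h,z]\Big/\prod_{k\le m}(h-kz)^{\ell_k},\qquad h|_{F_k}=H+kz .
\]

\begin{theorem}\label{th:proj}\leavevmode
\begin{enumerate}
\item The classes $\Phi(H^iq^k)$ form the Newton interpolation basis
\[
\Phi(H^iq^k)=(h-kz)^i\prod_{j<k}(h-jz)^{\ell_j}.
\]
\item The algebras of flow trees in the spaces $X_m$ form an inverse system. Its limit is a $\HC_d$-algebra $QH_d(\PP^r)=\prod_{k\ge0}H^\bullet(F_k)q^k$.
\item For $d=1$ and $r\ge1$, this is the algebra $H^\bullet(\PP^r)[[q]]$ defined by the genus zero Gromov--Witten classes of $\PP^r$.
\end{enumerate}
\end{theorem}

\begin{proof}
On $F_l$ we have $\eu(N^-)=\prod_{j<l}(H+(l-j)z)^{\ell_j}$. Divide the restriction of the polynomial in (1) to $F_l$ by this class. The result is $0$ for $l<k$, and $H^i$ for $l=k$. For $l>k$ it is $O(z^{-1})$, because $i<\ell_k$. So (1) follows from \eqref{eq:Phi}. The ring maps $H^\bullet_{\Gm}(X_{m+1})\to H^\bullet_{\Gm}(X_m)$ respect these bases, so (2) follows from Theorem~\ref{th:mirror}.

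Let $d=1$, and work modulo $q^{m+1}$. Put $I_l=\prod_{j=1}^l(H+jz)^{-r-1}$. The operator $\mathsf S$ from the proof of Lemma~\ref{lem:Phi} sends the element of $V[z]$ corresponding to a polynomial $g(h,z)$ to $\sum_lq^lI_l\,g(H+lz,z)$. By Theorems~\ref{th:exp} and~\ref{th:mirror},
\begin{equation}\label{eq:bigI}
\mathsf S(z+J(t))=z\sum_lq^lI_l\exp\bigl(\theta(t)(H+lz,z)/z\bigr),
\end{equation}
where each Taylor coefficient of $\theta$ is represented by a polynomial in $h$ and $z$.

Up to the customary change of the sign of $z$, every series of the form of the right hand side lies on the Lagrangian cone of $\PP^r$. This is \cite[Th.~1 and Ex.~1]{Gi4}; see also \cite{CK2}. Since $r\ge1$, we have $\mathsf S1=\sum q^lI_l=1+O(z^{-2})$. So the left hand side of \eqref{eq:bigI} is $z+t+O(z^{-1})$. It is therefore the big $J$-function $J_{\PP^r}(t)$.

The operator $\mathsf S$ does not depend on $t$. Hence
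\[
C(a,b)=(\partial J_{\PP^r})^{-1}\partial_a\partial_bJ_{\PP^r}=z^{-1}a\bullet_tb,
\]
where $\bullet_t$ is the big quantum product. The two algebras have the same connection, and (3) follows from Proposition~\ref{prop:pencil}.
\end{proof}

For general $d$, the hypergeometric series of the theory is
\[
\mathsf S1=\sum_{k\ge0}\frac{q^k}{\prod_{j<k}(H+(k-j)z)^{\ell_j}} .
\]
The underlying ring is $\QQ[[h]]$, with $H^iq^k$ corresponding to $h^{i+(r+1)\binom{k+d-1}{d}}$. For $d=1$ this is the familiar relation $H^{r+1}=q$.

\begin{remark}
Here is a check of Theorem~\ref{th:mirror} against classical geometry. Let $r=0$, so that $X_m$ parametrizes hypersurfaces, and let $n=\binom{m+d}{d}$. The input $q$ asks the hypersurface to pass through the marked point.

Order the monomials by degree, and let $s_k$ be the sum of the degrees of the first $k$ of them. The Newton polynomial $b_k$ of degree $k$ satisfies $b_k\equiv h^k-s_kzh^{k-1}$ modulo $z^2$. Hence
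\[
b_kb_l\equiv b_{k+l}+(s_{k+l}-s_k-s_l)\,z\,b_{k+l-1}\pmod{z^2}.
\]
Comparing restrictions to the binary strata, we find that the coefficient of $b_{n-1}$ in $\Omega_n(q,\ldots,q)$ is
\[
s_n\sigma-\sum_Is_{|I|}D_I .
\]
This is indeed the class of the configurations that lie on a hypersurface of degree $m$: the interpolation determinant has degree $s_n$, and vanishes to order $s_{|I|}$ along the diagonal indexed by $I$. For six points on a conic, $(s_2,\ldots,s_6)=(1,2,4,6,8)$.
\end{remark}

\section{The classification theorem}\label{sec:class}

In this section, $V$ is an ungraded vector space over a field $\Bbbk$ of characteristic zero, and we forget the grading of $\HC_d$. Let $A=(V,\cdot)$ be a commutative algebra, and let $R\in1+z\End(V)[[z]]$. The \emph{Givental transform} $A^R$ is the $\HC_d$-algebra $V_\ast$ for the product
\[
a\ast b=R(R^{-1}a\cdot R^{-1}b).
\]
Up to sign conventions, this is the action of \cite[Sec.~6]{DHSS}. Indeed, the $\psi$-class formula for that action commutes with the inclusions $T_{d,n}\subset T_{d+1,n}$, and on binary operations it is conjugation. We shall not use this comparison.

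\subsection{Koszul braces}
For $r\in\End(V)$, the braces of Koszul \cite{Ko} are
\[
K_n^r(a_1,\ldots,a_n)=\sum_{\varnothing\ne I\subseteq\un}(-1)^{n-|I|}\,r\Bigl(\prod_{i\in I}a_i\Bigr)\prod_{i\notin I}a_i .
\]
Their generating series is $e^{-s}r(e^s-1)$. For a symmetric $n$-linear operation $\kappa$ on $A$, put
\[
\delta\kappa(a,b;c_2,\ldots,c_n)=\kappa(ab,c_2,\ldots,c_n)-a\,\kappa(b,c_2,\ldots,c_n)-b\,\kappa(a,c_2,\ldots,c_n).
\]

\begin{lemma}\label{lem:brace}
Let $A$ be a smooth unital $\Bbbk$-algebra of finite type, and let $n\ge2$. If $\delta\kappa$ is symmetric in all its $n+1$ arguments, then $\kappa=K_n^r$ for some $r$. If $A$ is finite-dimensional and semisimple, then $r$ is unique.
\end{lemma}

\begin{proof}
Adjoin a new unit to $A$. The resulting algebra $B\cong\Bbbk\times A$ is smooth. Let $\fa$ be the kernel of the multiplication $B\otimes B\to B$. Regard it as a $B$-module through the first factor. The map $\mathsf da=1\otimes a-a\otimes1$ identifies $\fa$ with the free module $B\otimes A$, and
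\[
\mathsf da\,\mathsf db=\mathsf d(ab)-a\,\mathsf db-b\,\mathsf da .
\]
So $\kappa$ defines a $B$-linear map $\tilde\kappa\colon\Sym^n_B\fa\to A$, for which
\[
\delta\kappa(a,b;c_2,\ldots,c_n)=\tilde\kappa(\mathsf da\,\mathsf db,\mathsf dc_2,\ldots,\mathsf dc_n).
\]
The symmetry of $\delta\kappa$ says that a factor from $B\otimes B=B\oplus\fa$ may be moved from one argument of $\tilde\kappa$ to another. Hence $\tilde\kappa$ factors through $\Sym^n_{B\otimes B}\fa$.

Since $B$ is smooth, $\fa$ is locally generated by a regular sequence. This has two consequences. First, $\Sym^n_{B\otimes B}\fa=\fa^n$ \cite{Mi}. Second, each $\fa^k/\fa^{k+1}$ is a projective $B$-module, so $\fa^n$ is a direct summand of the $B$-module $\fa$. We may therefore extend $\tilde\kappa$ to a $B$-linear map $\fa\to A$. Such a map has the form $\mathsf da\mapsto r(a)$, and its value on $\mathsf da_1\cdots\mathsf da_n$ is $K_n^r(a_1,\ldots,a_n)$.

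If $A$ is semisimple, then $\fa^n=\fa$, so the extension is unique.
\end{proof}

\subsection{Algebras with a smooth underlying product}

\begin{theorem}\label{th:class}
Let $V$ be a $\HC_d$-algebra whose underlying commutative algebra $A$ is unital, of finite type, and smooth. Then $V=A^R$ for some $R\in1+z\End(V)[[z]]$. If $A$ is finite-dimensional and semisimple, then $R$ is unique.
\end{theorem}

\begin{proof}
For any $\HC_d$-algebra with underlying algebra $A$, put
\[
j(s)=z^{-d}J(z^ds)=\sum_{w\ge0}z^wj_w(s).
\]
For $m\ge2$, the part of $j_w$ of degree $m$ in $s$ is given by $\mu_m^{(p)}$ with $w=d(m-1)-1-p$. The top power of $\sigma$ is the class of a point, so $j_0=e^s-1$. For $w\ge1$, the series $j_w$ has no terms of degree less than
\[
n(w):=\lfloor w/d\rfloor+2 .
\]
Put also $\Gamma=(\partial j)^{-1}\partial\partial j=z^dC(z^ds)=\sum_wz^w\Gamma_w$, so that $\Gamma_0(a,b)=ab$. By Proposition~\ref{prop:pencil}, the terms of $\Gamma(a,b)$ with $m+1$ arguments, counting $a$ and $b$, are divisible by $z^{d(m-1)}$. So they are absent from $\Gamma_w$ when $m\ge n(w)$.

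\emph{Comparing two algebras.} Suppose that two such algebras satisfy $j'\equiv j$ modulo $z^w$, with $w\ge1$, and put $n=n(w)$. Write $j'_w-j_w=e^s\kappa(s)$. Let $\kappa_m$ be the multilinear components of $\kappa$; they vanish for $m<n$. Taking the coefficient of $z^w$ in $\partial_{\Gamma(a,b)}j=\partial_a\partial_bj$ for both algebras, we get
\[
(\Gamma'_w-\Gamma_w)(a,b)=e^{-s}(\partial_a\partial_b-\partial_{ab})(e^s\kappa)=\partial_a\partial_b\kappa+a\,\partial_b\kappa+b\,\partial_a\kappa-\partial_{ab}\kappa .
\]
The terms with $m+1$ arguments give
\begin{equation}\label{eq:kappa}
\kappa_{m+1}=\delta\kappa_m\qquad(m\ge n).
\end{equation}
In particular, $\delta\kappa_n$ is symmetric, and $\kappa_n=0$ implies $j'_w=j_w$.

\emph{Varying $R$.} By Theorem~\ref{th:exp}, the algebra $A^R$ has
\[
j=R(e^\vartheta-1),\qquad\vartheta(s)=z^{-d}R^{-1}\theta(z^ds)=\sum_wz^w\vartheta_w(s).
\]
Since $\theta$ is regular, the part of $\vartheta$ of degree $m$ is divisible by $z^{d(m-1)}$. Hence $\vartheta_0=s$, and $\vartheta_w$ has only terms of degree less than $n(w)$. Write $R=\sum R_wz^w$. For $w\ge1$ we have
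\[
e^{-s}j_w=\vartheta_w+e^{-s}R_w(e^s-1)+(\text{terms depending only on $R_{w'},\vartheta_{w'}$ with $w'<w$}).
\]
The left hand side has no terms of degree less than $n(w)$, so this equation determines $\vartheta_w$. By induction, $j$ modulo $z^w$ depends only on $R$ modulo $z^w$. Moreover, adding $r$ to $R_w$ changes the component of $e^{-s}j_w$ of degree $n(w)$ by exactly $K^r_{n(w)}$.

\emph{Conclusion.} Suppose that $R_1,\ldots,R_{w-1}$ have been chosen so that $V$ and $A^R$ have the same $j$ modulo $z^w$. For $w=1$ this is automatic. Compare the two algebras as above. By \eqref{eq:kappa} and Lemma~\ref{lem:brace}, we have $\kappa_{n(w)}=K^r_{n(w)}$ for some $r$. Correcting $R_w$ by $r$ makes $\kappa_{n(w)}$ vanish, and then the two series $j$ agree modulo $z^{w+1}$. Continuing in this way, we obtain $R$ for which they agree entirely, so $V=A^R$. In the semisimple case, Lemma~\ref{lem:brace} leaves no choice at any step.
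\end{proof}

In general, the freedom at the step $w$ consists of the operators with $K^r_{n(w)}=0$, that is, of differential operators of order at most $\lfloor w/d\rfloor+1$. This is precisely the fractional differential order of \cite[Def.~6.5]{DHSS}.

\begin{corollary}\label{cor:extend}
Let $d\le d'$. A $\HC_d$-algebra whose underlying algebra is as in Theorem~\ref{th:class} extends to a $\HC_{d'}$-algebra, and the extension is unique in the semisimple case. In particular, the genus zero classes of a semisimple cohomological field theory are the restrictions to $\overline{\mathcal M}_{0,n+1}$ of a unique system of symmetric classes on the spaces $T_{d,n}$ satisfying \eqref{eq:split}.
\end{corollary}

\begin{proof}
The $\HC_{d'}$-algebra $A^R$ restricts to the $\HC_d$-algebra $A^R$. Apply Theorem~\ref{th:class} to both $d$ and $d'$.
\end{proof}

\begin{remark}\label{rem:sharp}
Smoothness cannot be dropped. For any algebra $V_\ast$, Theorem~\ref{th:exp} gives
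\[
C(a,b)=(\partial\theta)^{-1}\bigl(z^{-d}\,\partial_a\theta\ast\partial_b\theta+\partial_a\partial_b\theta\bigr).
\]
So the family of products $C_d(t)$ is isomorphic to a constant family. Now take the Frobenius manifold of the $A_2$ singularity, and substitute $z\mapsto z^d$ in its connection. The product $C_d(t)$ is generically semisimple, but at $t=0$ it is that of $\Bbbk[x]/(x^2)$. The resulting $\HC_d$-algebra is therefore not of the form $V_\ast$, and in particular it is not a Givental transform of a commutative algebra.
\end{remark}

\end{document}
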